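\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Stabilization of the 3D Euler Equations by Three Scalar Controls]
{Global Feedback Stabilization of the 3D Euler Equations by Three Scalar Controls on Periodic Boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}


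\begin{abstract}
We show that the incompressible Euler equations on the three dimensional torus can be globally asymptotically stabilized by three scalar controls, given by a static and locally Lipschitz feedback. Every sufficiently smooth initial velocity, of any size, then produces a global classical solution which stays bounded by its initial norm and tends to rest. Near a uniform flow in a Diophantine direction, an explicit linear damping of rank two, supported in an arbitrarily small ball, is enough. The proof combines a diagonalization of the linearized problem with modified energy estimates at a low and a high order.
\end{abstract}

\maketitle

\section{Introduction}

The Euler equations describe an incompressible fluid without internal friction. Such a fluid cannot return to rest by itself, and in three dimensions its smooth periodic motions may even break down in finite time, see \cite{ABC}. A device which is meant to calm a flow can adjust only finitely many quantities. This leads to the control system
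\begin{equation}\label{euler}
\begin{cases}
u_t+u\cdot\nabla u+\nabla p=\sum_{j=1}^{J} f_j(t)\,g_j(x),\\
\nabla\cdot u=0,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
posed on the periodic box
\begin{equation}
x\in\T^d=\R^d/2\pi\Z^d,\qquad d\geq 2.
\end{equation}
Here $u$ is the velocity and $p$ the pressure. The vector fields $g_j$, called actuators, are fixed once and for all, and the scalars $f_j$ are the controls. A static feedback is a rule $f_j=f_j(u(t))$.

The earlier work closest to this problem falls into three groups. The first concerns ideal fluids with infinitely many controls. Exact boundary controllability is due to Coron \cite{C96} in two dimensions and to Glass \cite{G00} in three. Coron \cite{C99} then constructed a feedback which stabilizes the rest state in a simply connected planar domain, and Glass \cite{G05} treated multiply connected ones. Nersisyan \cite{N13} steered the flow in a planar strip to a uniform stream. In these results the control is an arbitrary function on a part of the boundary. In a related direction, Elgindi, Hu and \v{S}ver\'ak \cite{EHS} studied planar flows in which only some Fourier modes are damped.

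The second group concerns viscous fluids with finitely many controls. Viscosity leaves only finitely many modes to be stabilized, and local exponential stabilization was obtained in \cite{BT,BRS}, among other works. The recent preprint \cite{P1} finds the optimal number of actuators for semiglobal stabilization in three dimensions. Agrachev \cite{A} asked whether controls can be both finite dimensional and localized in space. For the controllability of the Navier--Stokes equations this question is addressed in \cite{NR,P2}, see also \cite{P3}.

The third group concerns \eqref{euler} itself. Agrachev and Sarychev \cite{AS} in two dimensions, and Nersisyan \cite{N10} in three, proved that finitely many Fourier modes can steer any state close to any other. Shirikyan \cite{S} showed that exact controllability fails. The controls in \cite{AS,N10} are computed in advance from the initial state. They come with no bound on the path of the fluid as the accuracy increases, so they do not give stability. Moreover, a linear feedback of finite rank is compact, and it is classical that compact feedback cannot make a conservative system in infinite dimensions decay uniformly \cite{Gi}. To our knowledge, two basic questions have remained open in every dimension. Can finitely many controls make an equilibrium of the Euler equations asymptotically stable? If so, can one feedback handle data of all sizes, including those which would otherwise blow up?

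We answer both questions affirmatively, with $d$ controls in dimension $d$.

Let us fix the notation. The measure on $\T^d$ has total mass one, $\jb{k}=(1+|k|^2)^{1/2}$, and $\la u,v\ra_\sigma=\sum_k\jb{k}^{2\sigma}u_k\cdot\overline{v_k}$ is the inner product of $H^\sigma$, with norm $\|\cdot\|_\sigma$. For an integer $\sigma\geq0$ and real fields,
\[
\la u,v\ra_\sigma=\sum_{|\alpha|\leq\sigma}c_{\sigma,\alpha}\int\partial^\alpha u\cdot\partial^\alpha v\,dx,\qquad c_{\sigma,\alpha}>0 .
\]
Let $U\in\R^d$ be a unit vector such that, for some $c_*>0$ and some integer $\tau\geq d$,
\begin{equation}\label{dio}
|U\cdot k|\geq c_*|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
Almost every unit vector has this property with $\tau=d$. Let $e_1,\dots,e_{d-1}$ be an orthonormal basis of $U^\perp$. Choose an even integer $q\geq50\tau$ and an integer $N\geq2q$, and put
\begin{equation}\label{par}
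M=N+5\tau,\quad n=M-\frac q2,\quad m=N-q+19\tau,\quad s=\frac q2+3\tau,\quad \theta=\frac{N-m}{2s}.
\end{equation}
Then $\frac12<\theta<1$, and $\theta\to1$ as $q\to\infty$. Finally, let $\varphi$ be a real function with
\begin{equation}\label{phi}
c\jb{k}^{-M}\leq|\varphi_k|\leq C\jb{k}^{-M},\qquad k\in\Z^d .
\end{equation}
Such a function belongs to $H^{N+3}$, and by Lemma \ref{bump} it can be supported in any prescribed ball. Our actuators are $U$ and $\varphi e_1,\dots,\varphi e_{d-1}$, so that the system becomes
\begin{equation}\label{sys}
u_t+u\cdot\nabla u+\nabla p=f_0\,U+\sum_{i=1}^{d-1}f_i\,\varphi\,e_i,\qquad\nabla\cdot u=0 .
\end{equation}
By a solution we always mean one in $C_tH^{N+1}\cap C^1_tH^N$.

The main result is the following.

\begin{theorem}\label{thm1}
There exist constants $\gamma,C>0$ and a real function $f_0(u)$ on the divergence free fields of $H^N$, Lipschitz on bounded sets and positively homogeneous of degree two, with the following property. Close the loop in \eqref{sys} by
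\begin{equation}\label{fb}
f_0=f_0(u),\qquad f_i=-\gamma\Big(\int u\cdot U\,dx\Big)\la u,\varphi e_i\ra_n,\quad 1\leq i\leq d-1 .
\end{equation}
Then every divergence free $u_0\in H^{N+1}$ gives rise to a unique global solution, and
\[
\sup_{t\geq0}\|u(t)\|_N\leq C\|u_0\|_N,\qquad \lim_{t\to\infty}\|u(t)\|_N=0 .
\]
\end{theorem}

The function $f_0$ is given in \eqref{f0}, and the convergence holds at an algebraic rate. Near the uniform flow $U$, the actuator $U$ is not needed and the feedback is linear.

\begin{theorem}\label{thm2}
There exist $\gamma,\varepsilon,C>0$ such that the following holds. If $u_0\in H^{N+1}$ is divergence free, $\int u_0\cdot U\,dx=1$ and $\|u_0-U\|_N\leq\varepsilon$, then
\begin{equation}\label{damp}
u_t+u\cdot\nabla u+\nabla p=-\gamma\sum_{i=1}^{d-1}\la u,\varphi e_i\ra_n\,\varphi e_i,\qquad\nabla\cdot u=0,
\end{equation}
has a unique global solution with datum $u_0$. For all $t\geq0$ it satisfies
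\begin{align*}
\|u(t)-U\|_\sigma&\leq C\|u_0-U\|_\sigma,\qquad\sigma=N,\ N+1,\\
\|u(t)-U\|_m&\leq C(1+t)^{-\theta}\|u_0-U\|_N .
\end{align*}
In particular $u(t)\to U$ in $H^N$.
\end{theorem}

The quantity $\int u\cdot U\,dx$ is conserved by \eqref{damp}, which is the reason for normalizing it. Since $n$ is an integer, the feedback in \eqref{damp} reads and pushes the fluid only on the support of $\varphi$.

The estimates of Theorem \ref{thm2} cannot be obtained with fewer controls or in a rational direction, and they fail for $\theta>1$. The next statement makes this precise. It allows arbitrary locally integrable controls.

\begin{proposition}\label{opt}
Consider \eqref{euler}, and let $U$ be any unit vector.

\textup{(a)} Let $g_1,\dots,g_J\in L^2$. Assume that $J\leq d-2$, or that $U\cdot k=0$ for some $k\in\Z^d\setminus\{0\}$. Then there are no $\varepsilon,C>0$ such that every smooth divergence free $u_0$ with mean $U$ and $\|u_0-U\|_N\leq\varepsilon$ admits controls and a global solution with
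$\int_0^\infty\|u-U\|_0^2\,dt\leq C\|u_0-U\|_N^2$.

\textup{(b)} Let $g_1,\dots,g_J\in H^{N+3}$ and $\frac d2+1<s_0\leq N$. If a global solution is bounded in $H^{N+1}$ and $\int_0^\infty\|u-U\|_{s_0}\,dt<\infty$, then $u_0\in H^{N+2}$.
\end{proposition}

\begin{remark}
The uniform actuator $U$ may be replaced by $U-\nabla\chi$, where $\chi$ is smooth, periodic and equal to $U\cdot x$ on most of a period cell. This changes only the pressure. Hence all actuators in Theorem \ref{thm1} can be placed in an arbitrarily thin neighborhood of the faces of the cell.
\end{remark}

\begin{remark}
The regularity is high and has not been optimized: for $d=\tau=3$ our choices require $N\geq300$. The profile $\varphi$ has finite smoothness, tied to $N$. We make no claim for $C^\infty$ actuators or for domains with walls.
\end{remark}

Both theorems reduce to one equation. Let $\PP$ be the Leray projection, $B(v,w)=\PP(v\cdot\nabla w)$, and
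\[
X^\sigma=\Big\{w\in H^\sigma:\ \nabla\cdot w=0,\ \int w\cdot U\,dx=0\Big\}.
\]
For $F\in U^\perp$ and $w\in X^N$ set $\Phi F=\PP(\varphi F)$ and $\Psi w=\sum_i\la w,\varphi e_i\ra_ne_i$. Write
\[
u=\mu U+w,\qquad\mu=\int u\cdot U\,dx .
\]
Then \eqref{sys}--\eqref{fb} is equivalent to $\mu'=f_0$ together with
\begin{equation}\label{w}
w_t+\mu\,(U\cdot\nabla+\gamma\Phi\Psi)w+B(w,w)=0,
\end{equation}
and Theorem \ref{thm2} is the case $\mu\equiv1$.

There are three difficulties. The first is that infinitely many modes must be damped through $d-1$ channels. The stream $U$ gives the mode $k$ the time frequency $U\cdot k$. These frequencies are dense in $\R$, but \eqref{dio} separates them at a polynomial rate. This lets us conjugate the linear part of \eqref{w} to a Fourier multiplier which damps every mode. Conjugation to a damped target system is the principle of Fredholm backstepping \cite{CL}. Diophantine constant fields have been used for the Euler equations in \cite{BM} and for MHD in \cite{CZZ}.

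The second difficulty is the main one. The damping vanishes at high frequency, so decay costs derivatives. The usual remedy is to couple a decaying energy of low order, by interpolation, with an energy of high order which is bounded or grows slowly. We use this device in the form found in Guo and Tice \cite{GT} and in Pan, Zhou and Zhu \cite{PZZ}. It normally rests on the time integrability of a norm that controls $\nabla u$, and Proposition \ref{opt}(b) shows that this is not available here: while the feedback works on a high mode, it keeps shaking all the low ones. Our observation is that this forced response is smooth in space and oscillates along the stream. It is therefore a material derivative up to quadratic terms, and a cubic correction of the energy removes it. Corrections of this type go back to the normal forms of Shatah \cite{Sh} and the modified energies of \cite{HITW}.

The third difficulty is that at rest there is no stream. We use $f_0$ to create one whose speed follows a large multiple of the norm of $w$. The idea of an auxiliary flow with amplitude proportional to the size of the state is due to Coron \cite{C99}.

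\section{Energy estimates and the proofs of the main results}

\subsection{Preliminaries}
We write $a\lesssim b$ for $a\leq Cb$, where $C$ depends only on $d,U,\tau,q,N,\varphi$, and also on $\gamma$ once it has been fixed in Proposition \ref{diag}. From \eqref{par} one checks that
\begin{equation}\label{ineq}
m-s>\tfrac d2+1,\qquad m+s\leq N,\qquad s\leq q,\qquad N+1-q\leq m,\qquad n\leq N.
\end{equation}

We use the standard local theory, which is Kato's theorem \cite{K} for the pair $H^{N+1}\subset H^N$. \emph{Let $F$ map divergence free fields of $H^N$ to divergence free fields of $H^{N+1}$, and be Lipschitz on bounded sets. Then $u_t+B(u,u)=F(u)$ has a unique local solution for each divergence free datum in $H^{N+1}$, and the solution continues as long as $\|u\|_{N+1}$ stays bounded.} This applies to the closed loop systems of both theorems.

\begin{lemma}\label{bump}
Every ball in $\T^d$ contains the support of a real function satisfying \eqref{phi}.
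\end{lemma}

\begin{proof}
After a translation, the ball is centered at $0$. Let $\mathcal G$ be the function on $\R^d$ with Fourier transform $\jb{\xi}^{-M}$. Let $\psi\in C_c^\infty(\R^d)$ be real, even and nonzero, with small support, and put $\varphi=(\psi*\psi)\,\mathcal G$. Its Fourier transform is a positive multiple of $\hat\psi^2*\jb{\cdot}^{-M}$, and $\hat\psi^2\geq0$ is a Schwartz function. Now \eqref{phi} follows from Peetre's inequality
\[
\jb{\xi}^{-M}\jb{\xi'}^{-M}\lesssim\jb{\xi-\xi'}^{-M}\lesssim\jb{\xi}^{-M}\jb{\xi'}^{M}.\qedhere
\]
\end{proof}

The Fourier coefficients of $w\in X^\sigma$ lie in the spaces
\[
E_0=\{e\in\mathbb C^d:e\cdot U=0\},\qquad E_k=\{e\in\mathbb C^d:e\cdot k=0\}\quad(k\neq0),
\]
all of dimension $d-1$. Let $P_k$ be the orthogonal projection onto $E_k$. Then $(\Phi F)_k=\Phi_kF$ and $\Psi w=\sum_k\Psi_kw_k$, where
\[
\Phi_k=\varphi_kP_k:E_0\to E_k,\qquad\Psi_k=\jb{k}^{2n}\Phi_k^*:E_k\to E_0 .
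\]
For $F\in E_0$ and $k\neq0$ we have $|F\cdot k|^2\leq|F|^2(|k|^2-(U\cdot k)^2)$, hence $|P_kF|\geq|F|\,|U\cdot k|/|k|$. So $\Phi_k$ and $\Psi_k$ are invertible, and since $2n=2M-q$,
\begin{equation}\label{Phi}
|\Phi_k|\lesssim\jb{k}^{-M},\quad|\Phi_k^{-1}|\lesssim\jb{k}^{M+\tau+1},\quad
|\Psi_k|\lesssim\jb{k}^{M-q},\quad|\Psi_k|\,|\Psi_k^{-1}|\lesssim\jb{k}^{\tau+1}.
\end{equation}
As $M-q=m-14\tau$, the operator $\Psi$ is bounded on $X^{m-1}$.

The next proposition contains all the linear analysis that we need.

\begin{proposition}\label{diag}
If $\gamma>0$ is small enough, there are real linear operators $\Gamma,K,L$ with the following properties.

\textup{(i)} $\Gamma$ is a Fourier multiplier, given by matrices $\Gamma_j:E_j\to E_j$ with
\[
|\Gamma_j|\lesssim\jb{j}^{-q},\qquad\re\,(\Gamma_je\cdot\bar e)\gtrsim\jb{j}^{-2s}|e|^2 .
\]

\textup{(ii)} $K$ and $L$ are bounded from $X^{m-1}$ to $X^{N+3}\cap W^{N+3,\infty}$, and $T=I+K$ is an isomorphism of $X^\sigma$ for $m-1\leq\sigma\leq N+1$.

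\textup{(iii)} On $X^m$ we have
\begin{equation}\label{conj}
(U\cdot\nabla+\gamma\Phi\Psi)\,T=T\,(U\cdot\nabla+\Gamma),\qquad
(U\cdot\nabla)L-L\,(U\cdot\nabla+\Gamma)=K .
\end{equation}
\end{proposition}

\begin{proof}
In this proof the implicit constants do not depend on $\gamma$. For $j\neq k$ put $\delta_{jk}=U\cdot(j-k)$, so that $|\delta_{jk}|^{-1}\lesssim\jb{j}^\tau\jb{k}^\tau$. The matrices $S_k=\Psi_k\Phi_k$ on $E_0$ are Hermitian, with $|S_k|\lesssim\jb{k}^{-q}$ and $S_{-k}=S_k$.

\textbf{Step 1.} We reduce \eqref{conj} to one matrix equation for each $j$. We look for $K$ and $L$ with blocks $K_{kj},L_{kj}:E_j\to E_k$ which vanish for $k=j$. Given a matrix $Y=Y_j$ on $E_0$, define
\begin{equation}\label{defs}
\Gamma_j=\gamma\Phi_jY\Psi_j,\quad R_{kj}=(i\delta_{jk}+\Gamma_j)^{-1},\quad
K_{kj}=\gamma\Phi_kY\Psi_jR_{kj},\quad L_{kj}=-K_{kj}R_{kj}.
\end{equation}
The second identity in \eqref{conj} then holds block by block. The first one, applied to the mode $j$, says that
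\[
\Gamma_j=\gamma\Phi_j\Big(\Psi_j+\sum_{l\neq j}\Psi_lK_{lj}\Big),\qquad
K_{kj}(i\delta_{jk}+\Gamma_j)=\gamma\Phi_k\Big(\Psi_j+\sum_{l\neq j}\Psi_lK_{lj}\Big).
\]
Both relations hold if the expression in brackets equals $Y\Psi_j$, that is, if
\[
Y=I+\gamma\sum_{k\neq j}S_kY\Psi_jR_{kj}\Psi_j^{-1}.
\]
We insert
\begin{equation}\label{res}
R_{kj}=(i\delta_{jk})^{-1}(I-\Gamma_jR_{kj})
\end{equation}
and obtain the equivalent equation
\begin{equation}\label{fix}
Y=(I+iZ)^{-1}\big(I-\mathcal R(Y)\big),
\end{equation}
where
\[
Z=\gamma\sum_{k\neq j}\frac{S_k}{\delta_{jk}},\qquad
\mathcal R(Y)=\gamma\sum_{k\neq j}\frac{1}{i\delta_{jk}}S_kY\Psi_j\Gamma_jR_{kj}\Psi_j^{-1}.
\]

\textbf{Step 2.} We solve \eqref{fix}. The matrix $Z$ is Hermitian and $|Z|\lesssim\gamma\jb{j}^\tau$, so $|Z|\leq\jb{j}^\tau$ for small $\gamma$. Thus $Y^0=(I+iZ)^{-1}$ has norm at most one, and its Hermitian part is $(I+Z^2)^{-1}\geq\frac12\jb{j}^{-2\tau}$. Let $Y$ belong to the ball
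\[
|Y-Y^0|\leq\tfrac14\jb{j}^{-2\tau}.
\]
Then $|Y|\leq2$, and the Hermitian part of $Y$ is at least $\frac14\jb{j}^{-2\tau}$. Since $\Gamma_j=\gamma\jb{j}^{2n}\Phi_jY\Phi_j^*$, we get from \eqref{Phi}
\begin{equation}\label{Gam}
|\Gamma_j|\lesssim\gamma\jb{j}^{-q},\qquad\re\,(\Gamma_je\cdot\bar e)\gtrsim\gamma\jb{j}^{-q-4\tau-2}|e|^2 .
\end{equation}
In particular $R_{kj}$ exists and $|\Gamma_jR_{kj}|\lesssim\jb{j}^{4\tau+2}$. By \eqref{res},
\begin{equation}\label{R}
|R_{kj}|\lesssim\jb{j}^{5\tau+2}\jb{k}^\tau .
\end{equation}
Consequently the series for $\mathcal R$ converges uniformly on the ball, and
\[
|\mathcal R(Y)|\lesssim\gamma^2\jb{j}^{7\tau+3-q}\sum_k\jb{k}^{2\tau-q}\lesssim\gamma^2\jb{j}^{-2\tau}.
\]
If $\gamma$ is small, independently of $j$, the right hand side of \eqref{fix} maps the ball continuously into itself. Brouwer's theorem gives a solution $Y_j$.

If $Y$ solves \eqref{fix} for $j$, then $\overline Y$ solves it for $-j$, so we may choose $Y_{-j}=\overline{Y_j}$ for $j\neq0$. For $j=0$ we have $Z=0$, and $\mathcal R$ preserves real matrices because the terms $k$ and $-k$ are then conjugate. In this case we apply Brouwer's theorem among real matrices. With these choices $\Gamma,K,L$ are real.

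\textbf{Step 3.} Property (i) follows from \eqref{Gam}, as $q+4\tau+2\leq2s$. By \eqref{Phi}, \eqref{defs} and \eqref{R},
\[
|K_{kj}|+|L_{kj}|\lesssim\gamma\jb{k}^{2\tau-M}\jb{j}^{M-q+10\tau+4}=\gamma\jb{k}^{-N-3\tau}\jb{j}^{m-4\tau+4}.
\]
Since $\tau\geq d\geq2$, we have $3\tau-3>d$ and $4\tau-5>d/2$. The Cauchy--Schwarz inequality in $j$ yields
\[
\sum_k\jb{k}^{N+3}\big(|(Kz)_k|+|(Lz)_k|\big)\lesssim\gamma\|z\|_{m-1}.
\]
This proves the bounds in (ii), and for small $\gamma$ the operator $T$ is inverted by a Neumann series. The identities \eqref{conj} hold on trigonometric polynomials and extend to $X^m$ by density.
\end{proof}

From now on $\gamma$ is fixed. Let $\mu$ be a $C^1$ function of time and let $w$ solve \eqref{w}. We introduce
\[
z=T^{-1}w,\qquad y=Kz,\qquad\xi=Lz,\qquad\cN=-T^{-1}B(w,w).
\]
Thus $w=z+y$, where $y$ is the forced response mentioned in the introduction. By \eqref{conj},
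\begin{equation}\label{z}
z_t+\mu(U\cdot\nabla+\Gamma)z=\cN,\qquad\xi_t+\mu U\cdot\nabla\xi=\mu y+L\cN .
\end{equation}
Since $\cN=-B(w,w)-K\cN$, we may also write
\[
\cN=-B(w,z)-B(z,y)+h,\qquad h=-K\cN-B(y,y).
\]
As $H^{m-1}$ is an algebra, $\|\cN\|_{m-1}\lesssim\|z\|_m^2$, and therefore
\begin{equation}\label{smooth}
\|y\|_{W^{N+3,\infty}}+\|\xi\|_{W^{N+3,\infty}}\lesssim\|z\|_m,\qquad
\|h\|_{N+1}+\|L\cN\|_{W^{N+3,\infty}}\lesssim\|z\|_m^2 .
\end{equation}

We now define the quantities in which the estimates are expressed. Throughout, $\sigma\in\{m,N,N+1\}$. For $z\neq0$ let
\begin{equation}\label{AD}
A=\|z\|_m^{\beta}\|z\|_N^{1-\beta},\qquad D=\frac{\|z\|_{m-s}}{\|z\|_m},\qquad\rho=\frac{\|z\|_m}{\|z\|_N},\qquad\beta=1-\frac1{2\theta}\in(0,\tfrac12).
\end{equation}
Here $A$ is an amplitude and $D^2\leq1$ is the damping rate at the order $m$. Since $N-m=2\theta s$, interpolation gives $\|z\|_m^{2\theta+1}\leq\|z\|_{m-s}^{2\theta}\|z\|_N$. Together with $\|z\|_m=A\rho^{1/(2\theta)}$, this shows that
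\begin{equation}\label{int}
\rho\leq D^{2\theta}\leq D,\qquad\|z\|_m\leq AD,\qquad\|z\|_{m-s}\leq AD^2 .
\end{equation}
We also have
\begin{equation}\label{Gz}
\|\Gamma z\|_\sigma\lesssim\|z\|_{\sigma-q}\leq D\|z\|_\sigma .
\end{equation}
Indeed, by \eqref{ineq}, $\|z\|_{m-q}\leq\|z\|_{m-s}$, while $\|z\|_{\sigma-q}\leq\|z\|_m=\rho\|z\|_N$ for $\sigma\geq N$.

Finally, for a vector field $v$ put
\[
\mathcal B_\alpha(v,z)=[\partial^\alpha,v\cdot\nabla]z+\partial^\alpha(z\cdot\nabla v),\qquad
Q_\sigma(v,z)=\sum_{|\alpha|\leq\sigma}c_{\sigma,\alpha}\int\mathcal B_\alpha(v,z)\cdot\partial^\alpha z\,dx .
\]
By the Leibniz rule, $Q_\sigma(v,z)$ is a fixed finite linear combination of integrals
\begin{equation}\label{mono}
\int\partial^{\alpha''}v_i\;\partial^{\alpha'}z_j\;\partial^{\alpha}z_l\,dx,\qquad|\alpha''|\leq\sigma+1,\quad|\alpha'|,|\alpha|\leq\sigma,
\end{equation}
where the subscripts now denote components. When $\mu>0$, the modified energies are
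\begin{equation}\label{E}
\cE_\sigma=\|z\|_\sigma^2+\frac2\mu\,Q_\sigma(\xi,z),\qquad\cA=\cE_m^{\beta/2}\,\cE_N^{(1-\beta)/2}.
\end{equation}

\subsection{\textit{A priori} estimates}
We begin with a rough bound which needs neither smallness nor a sign of $\mu$. Let $\cD=\partial_t+(\mu U+w)\cdot\nabla$ be the material derivative.

\begin{lemma}\label{rough}
While $z\neq0$, we have for $|\alpha|\leq\sigma$
\begin{equation}\label{Dz}
\|\cD\partial^\alpha z\|_0\lesssim\big(|\mu|D+\|z\|_m\big)\|z\|_\sigma,
\end{equation}
and there is a constant $C_0$ such that
\begin{equation}\label{crude}
\Big|\frac d{dt}\log\|z\|_\sigma\Big|\leq C_0\big(|\mu|+\|z\|_N\big)D .
\end{equation}
In particular, a solution with $z(0)\neq0$ never vanishes.
\end{lemma}

\begin{proof}
We have $B(w,z)+B(z,y)=w\cdot\nabla z+z\cdot\nabla y+\nabla\Pi$, where
\[
-\Delta\Pi=\sum_{i,j}\big(\partial_iz_j\,\partial_jz_i+2\,\partial_iy_j\,\partial_jz_i\big).
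\]
Applying $\partial^\alpha$ to the first equation in \eqref{z}, we find
\begin{equation}\label{trans}
\cD\partial^\alpha z=-\mu\Gamma\partial^\alpha z-[\partial^\alpha,z\cdot\nabla]z-\mathcal B_\alpha(y,z)-\nabla\partial^\alpha\Pi+\partial^\alpha h .
\end{equation}
The Moser inequalities, \eqref{ineq} and \eqref{smooth} give
\begin{equation}\label{moser}
\begin{split}
\|[\partial^\alpha,z\cdot\nabla]z\|_0&\lesssim\|\nabla z\|_{L^\infty}\|z\|_\sigma\lesssim\|z\|_{m-s}\|z\|_\sigma,\\
\|\mathcal B_\alpha(y,z)\|_0+\|\nabla\Pi\|_\sigma+\|h\|_\sigma&\lesssim\|z\|_m\|z\|_\sigma .
\end{split}
\end{equation}
With \eqref{Gz} this proves \eqref{Dz}.

The field $\mu U+w$ is $C^1$ and divergence free, and the right hand side of \eqref{trans} is continuous in time with values in $L^2$. Hence $\partial^\alpha z$, composed with the volume preserving flow of this field, is a $C^1$ curve in $L^2$. It follows that $\|z\|_\sigma^2$ and the integrals \eqref{mono} with $v=\xi$ can be differentiated in time by applying $\cD$ to each factor, even when $\sigma=N+1$. Now \eqref{crude} follows from \eqref{Dz} and $\|z\|_m\leq D\|z\|_N$.
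\end{proof}

The error in \eqref{crude} is linear in $D$, whereas the damping is quadratic in $D$. The next lemma shows that for the modified energies all errors are quadratic as well.

\begin{lemma}\label{key}
There are constants $\varepsilon_0,c_1,C_1>0$ with the following property. Suppose that on some time interval $z\neq0$, $\mu>0$ and $A\leq\varepsilon_0\mu$, and put
\[
\zeta=\frac{\mu'}{\mu^2},\qquad G=A\,(D^2+\zeta^2).
\]
Then, on that interval, $\frac12\|z\|_\sigma^2\leq\cE_\sigma\leq2\|z\|_\sigma^2$, and
\begin{align}
(\log\cE_m)'&\leq-c_1\mu D^2+C_1G,\label{low}\\
(\log\cE_\sigma)'&\leq C_1G,\qquad\sigma=N,\ N+1,\label{high}\\
(\log\cA)'&\leq-c_1\mu D^2+C_1G .\label{mix}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{smooth} and \eqref{mono},
\begin{equation}\label{Q}
|Q_\sigma(\xi,z)|\lesssim\|z\|_m\|z\|_\sigma^2\leq A\|z\|_\sigma^2 .
\end{equation}
This gives the equivalence of $\cE_\sigma$ and $\|z\|_\sigma^2$ if $\varepsilon_0\leq1$ is small. The rest of the proof has two steps.

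\textbf{Step 1.} We differentiate the two parts of $\cE_\sigma$. Multiply \eqref{trans} by $c_{\sigma,\alpha}\partial^\alpha z$, integrate and sum over $\alpha$. The pressure drops out, and we obtain
\begin{equation}\label{s1}
\frac12\frac d{dt}\|z\|_\sigma^2+\mu\la\Gamma z,z\ra_\sigma=-Q_\sigma(y,z)+I_1+I_2,
\end{equation}
with
\[
I_1=-\sum_{|\alpha|\leq\sigma}c_{\sigma,\alpha}\int[\partial^\alpha,z\cdot\nabla]z\cdot\partial^\alpha z\,dx,\qquad I_2=\la h,z\ra_\sigma .
\]
By the second equation in \eqref{z},
\[
\cD\partial^{\alpha''}\xi=\mu\,\partial^{\alpha''}y+\big(\partial^{\alpha''}L\cN+w\cdot\nabla\partial^{\alpha''}\xi\big).
\]
For $|\alpha''|\leq N+2$ the bracket is bounded in $L^\infty$ by $C\|z\|_m^2$, thanks to \eqref{smooth}. We differentiate each integral \eqref{mono} with $v=\xi$, and use \eqref{Dz} when $\cD$ falls on a factor of $z$. This gives
\begin{equation}\label{s2}
\frac d{dt}\Big(\frac1\mu Q_\sigma(\xi,z)\Big)=Q_\sigma(y,z)+I_3+I_4,
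\end{equation}
where
\[
|I_3|\lesssim\Big(\frac{\|z\|_m^2}\mu+D\|z\|_m\Big)\|z\|_\sigma^2,\qquad I_4=-\zeta\,Q_\sigma(\xi,z).
\]
The terms $Q_\sigma(y,z)$ cancel in the sum of \eqref{s1} and \eqref{s2}, so that
\begin{equation}\label{s3}
\tfrac12\cE_\sigma'+\mu\la\Gamma z,z\ra_\sigma=I_1+I_2+I_3+I_4 .
\end{equation}

\textbf{Step 2.} We show that each $I_i$ is at most $CG\|z\|_\sigma^2$. By \eqref{moser} and \eqref{int},
\[
|I_1|\lesssim\|z\|_{m-s}\|z\|_\sigma^2\leq AD^2\|z\|_\sigma^2 .
\]
For $I_2$ with $\sigma=m$, we use $m+s\leq N$ and \eqref{smooth} to get
\[
|I_2|\leq\|h\|_{m+s}\|z\|_{m-s}\lesssim AD^2\|z\|_m^2 .
\]
For $\sigma\geq N$, the bounds $\|z\|_m\leq AD$ and $\|z\|_m\leq D\|z\|_\sigma$ give
\[
|I_2|\lesssim\|z\|_m^2\|z\|_\sigma\leq AD^2\|z\|_\sigma^2 .
\]
Since $A\leq\mu$, we also have by \eqref{int} and \eqref{Q}
\[
|I_3|\lesssim\Big(\frac{A^2D^2}\mu+AD^2\Big)\|z\|_\sigma^2\lesssim AD^2\|z\|_\sigma^2,\qquad
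|I_4|\lesssim AD|\zeta|\,\|z\|_\sigma^2\leq G\|z\|_\sigma^2 .
\]
By Proposition \ref{diag}(i), $\la\Gamma z,z\ra_\sigma\geq0$ and $\la\Gamma z,z\ra_m\gtrsim\|z\|_{m-s}^2=D^2\|z\|_m^2$. Dividing \eqref{s3} by $\cE_\sigma$ proves \eqref{low} and \eqref{high}. Their combination gives \eqref{mix} after $c_1$ is decreased.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Here $\mu\equiv1$, $\zeta=0$ and $w=u-U$. We may assume $z(0)\neq0$, and we put $\delta=\|z(0)\|_N\lesssim\varepsilon$. Let $\varepsilon_1=\min\{\varepsilon_0,c_1/(2C_1)\}$, and take $\varepsilon$ so small that $A(0)\leq\delta\leq\varepsilon_1/4$.

As long as $A\leq\varepsilon_1$, Lemma \ref{key} gives $A/\sqrt2\leq\cA\leq\sqrt2A$ and
\begin{equation}\label{t2}
\cA'\leq-\tfrac12c_1D^2\cA,\qquad(\log\cE_m)'\leq-\tfrac12c_1D^2 .
\end{equation}
So $A(t)\leq2A(0)\leq\varepsilon_1/2$. By continuity, \eqref{t2} holds on the whole interval of existence. Integrating its first inequality, we get
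\[
\int_0^tG\,dt'=\int_0^tAD^2\,dt'\lesssim A(0)\leq1 .
\]
Then \eqref{high} yields $\|z(t)\|_\sigma\lesssim\|z(0)\|_\sigma$ for $\sigma=N,N+1$. In particular the solution is global.

Next, by \eqref{int} and the bound just proved, $D^2\geq\rho^{1/\theta}\gtrsim(\cE_m/\delta^2)^{1/(2\theta)}$. The second inequality in \eqref{t2} becomes
\[
\frac d{dt}\Big(\frac{\cE_m}{\delta^2}\Big)^{-1/(2\theta)}\geq c>0 .
\]
Since $\cE_m(0)\leq2\delta^2$, it follows that $\cE_m(t)\lesssim\delta^2(1+t)^{-2\theta}$. The estimates for $w=Tz$ follow from Proposition \ref{diag}(ii), and the convergence in $H^N$ follows by interpolation between $H^m$ and $H^{N+1}$. \qed

\subsection{Proof of Theorem \ref{thm1}}
Let $\kappa=5C_0$, with $C_0$ as in \eqref{crude}, and let $\Lambda\geq1$ be a large constant to be chosen. For $u=\mu U+w$ we define
\begin{equation}\label{f0}
r=\Lambda\|T^{-1}w\|_N,\qquad\lambda=|\mu|+r,\qquad f_0(u)=\kappa\lambda\,(r-\mu).
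\end{equation}
This function is Lipschitz on bounded sets of $H^N$ and positively homogeneous of degree two. Implicit constants below are independent of $\Lambda$, and $C_\Lambda$ denotes constants which may depend on it.

If $w(0)=0$, the solution is given by $w\equiv0$ and $\mu'=-\kappa|\mu|\mu$, and the conclusion is clear. Assume that $w(0)\neq0$. Then $r>0$ by Lemma \ref{rough}, and we can define the tracking error $\eta=\mu/r-1$. From $\mu'=f_0$ and \eqref{crude},
\begin{equation}\label{eta}
\eta'=-\kappa\lambda\eta-(1+\eta)\frac{r'}r,\qquad\Big|\frac{r'}r\Big|\leq C_0\lambda D\leq C_0\lambda .
\end{equation}

\textbf{Step 1.} The stream reaches the required speed in finite time. Whenever $|\eta|\geq\frac12$ we have $1+|\eta|\leq3|\eta|$, and \eqref{eta} gives
\begin{equation}\label{ramp}
|\eta|'\leq-2C_0\lambda|\eta| .
\end{equation}
Hence the condition $|\eta|\leq\frac12$ persists once it holds. If it holds initially, put $t_1=0$. Otherwise let $[0,t_1)$ be the largest interval on which the solution exists and $|\eta|>\frac12$. On this interval \eqref{ramp} implies $\exp(2C_0\int_0^t\lambda)\leq2|\eta(0)|$, and so by \eqref{crude}
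\[
(2|\eta(0)|)^{-1/2}\leq\frac{\|z(t)\|_\sigma}{\|z(0)\|_\sigma}\leq(2|\eta(0)|)^{1/2}.
\]
Thus $\lambda\geq r$ is bounded below by a positive number, which forces $t_1<\infty$. Moreover
\[
r(t)\leq\big(2\,r(0)\,|\mu(0)-r(0)|\big)^{1/2}\leq C_\Lambda\|u_0\|_N .
\]
Since $\mu'$ has the sign of $r-\mu$, we have $|\mu|\leq\max\{|\mu(0)|,\sup r\}$. As $\|z\|_{N+1}$ is bounded too, the solution continues beyond $t_1$. In both cases we conclude that
\begin{equation}\label{first}
\sup_{0\leq t\leq t_1}\|u(t)\|_N\leq C_\Lambda\|u_0\|_N,\qquad|\eta(t)|\leq\tfrac12\quad\text{for }t\geq t_1 .
\end{equation}

\textbf{Step 2.} We construct a Lyapunov function for $t\geq t_1$. There we have
\[
\frac r2\leq\mu\leq\frac{3r}2,\qquad\mu\leq\lambda\leq3\mu,\qquad A\leq\|z\|_N\leq\frac{2\mu}\Lambda,\qquad|\zeta|=\frac{\kappa\lambda r|\eta|}{\mu^2}\leq6\kappa|\eta| .
\]
So Lemma \ref{key} applies if $\Lambda\geq2/\varepsilon_0$, and
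\begin{equation}\label{G}
G\lesssim A\,(D^2+\eta^2)\lesssim\Lambda^{-1}\mu\,(D^2+\eta^2).
\end{equation}
By \eqref{eta} and Young's inequality,
\[
(\eta^2)'\leq-2\kappa\lambda\eta^2+3C_0\lambda|\eta|D\leq-\kappa\mu\eta^2+3C_0\mu D^2 .
\]
Put
\[
\cL=\cA\,e^{a\eta^2},\qquad a=\frac{c_1}{6C_0}.
\]
Then $\cL$ is comparable to $A$. Combining \eqref{mix} with the last two estimates, we find for large $\Lambda$
\begin{equation}\label{Lyap}
(\log\cL)'\leq-c_2\,\mu\,(D^2+\eta^2),
\end{equation}
where $c_2>0$ does not depend on $\Lambda$. In particular $\cL$ is decreasing. By \eqref{G} and \eqref{Lyap},
\begin{equation}\label{GL}
G\lesssim\frac A\mu\,\frac{|\cL'|}\cL\lesssim\frac{|\cL'|}{\Lambda\|z\|_N}\lesssim\frac1\Lambda\,\frac{|\cL'|}\cL .
\end{equation}

We insert the middle bound of \eqref{GL} into \eqref{high} with $\sigma=N$. This gives $(\cE_N^{1/2})'\lesssim|\cL'|$, and hence
\[
\|z(t)\|_N\lesssim\|z(t_1)\|_N+\cL(t_1)\lesssim\|z(t_1)\|_N .
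\]
Together with $\mu\leq\frac32r$ and \eqref{first}, this proves $\|u(t)\|_N\leq C_\Lambda\|u_0\|_N$ on the whole interval of existence. Then $\lambda$ is bounded, so by \eqref{crude} the norm $\|z\|_{N+1}$ grows at most exponentially, and the solution is global.

The last bound of \eqref{GL}, inserted into \eqref{high} with $\sigma=N+1$, gives the much slower growth
\begin{equation}\label{top}
\|z(t)\|_{N+1}\lesssim\|z(t_1)\|_{N+1}\Big(\frac{\cL(t_1)}{\cL(t)}\Big)^{C_2/\Lambda},
\end{equation}
with $C_2$ independent of $\Lambda$. We now fix $\Lambda$ so large that, in addition to the previous requirements, $C_2/\Lambda\leq\vartheta/2$, where $\vartheta=1/(N+1-m)$.

\textbf{Step 3.} It remains to prove convergence. In this step constants may depend on $u_0$. By \eqref{AD} we have $\rho=(A/\|z\|_N)^{1/\beta}$. Since $D\geq\rho$, $2/\beta>1$ and $\|z\|_N$ is bounded,
\[
\mu D^2\geq\tfrac12\|z\|_N\,\rho^2=\tfrac12A^{2/\beta}\|z\|_N^{1-2/\beta}\geq c\,\cL^{2/\beta}.
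\]
So \eqref{Lyap} yields $\cL'\leq-c\,\cL^{1+2/\beta}$, and therefore $\cL(t)\leq C(1+t)^{-\beta/2}$. Finally, we interpolate and use $\|z\|_m\leq A\leq C\cL$ and \eqref{top}:
\[
\|z\|_N\leq\|z\|_m^{\vartheta}\,\|z\|_{N+1}^{1-\vartheta}\leq C\cL^{\vartheta/2}.
\]
As $0<\mu\leq\frac32\Lambda\|z\|_N$, we obtain $\|u(t)\|_N\leq C(1+t)^{-\beta\vartheta/4}$. This completes the proof. \qed

\subsection{Proof of Proposition \ref{opt}}
In both parts we set $w=u-U$, so that
\begin{equation}\label{ol}
w_t+U\cdot\nabla w+B(w,w)=\sum_jf_j\,\PP g_j .
\end{equation}

(a) There is a nonzero complex divergence free trigonometric polynomial $\psi$ which is orthogonal in $L^2$ to all $g_j$ and satisfies $U\cdot\nabla\psi=i\omega\psi$ with $\omega\in\R$. Indeed, if $J\leq d-2$, take any $k\neq0$ and look for $\psi$ in the $(d-1)$-dimensional space $E_ke^{ik\cdot x}$. If $U\cdot k=0$, look for it among the fields with frequencies $k,2k,\dots,(J+1)k$. Testing \eqref{ol} with $\psi$ gives
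\[
\Big|\frac d{dt}\big(e^{i\omega t}\la w,\psi\ra_0\big)\Big|\leq C_\psi\|w\|_0^2 .
\]
If the stated estimate held, then $\la w,\psi\ra_0$ would tend to zero along a sequence of times, and hence $|\la w(0),\psi\ra_0|\leq C\|w(0)\|_N^2$. This is false for $w(0)=\delta\re\psi$ and small $\delta>0$, because the left hand side equals $\frac\delta2\|\psi\|_0^2$.

(b) Here constants may depend on the actuators and on $\sup_t\|w\|_{N+1}$. Let $\mathcal P$ be the $L^2$-orthogonal projection onto the span of the $\PP g_j$. Put $\tilde y=\mathcal Pw$ and $\tilde z=w-\tilde y$, so that $\|\tilde y\|_{N+3}\lesssim\|w\|_0$. Applying $I-\mathcal P$ to \eqref{ol} eliminates the controls:
\[
\tilde z_t+U\cdot\nabla\tilde z+B(w,\tilde z)+B(\tilde z,\tilde y)=\tilde h,
\]
where
\[
\tilde h=-U\cdot\nabla\tilde y-B(\tilde y,\tilde y)+\mathcal P\big(U\cdot\nabla w+B(w,w)\big),\qquad\|\tilde h\|_{N+2}\lesssim\|w\|_{s_0}.
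\]

For $R\geq1$ let $W$ be the multiplier with symbol $W(k)=\jb{k}^{N+2}(1+|k|^2/R^2)^{-1}$. The symbol is radially increasing, and uniformly in $R$ it satisfies $W(3k)\lesssim W(k)$ and $|\nabla W(k)|\lesssim W(k)/\jb{k}$. Separating the cases $|j|\leq|l|/2$ and $|j|>|l|/2$, we get
\[
W(j+l)\lesssim W(j)+W(l),\qquad|W(j+l)-W(l)|\,|l|\lesssim|j|\,W(l)+W(j)\,|l| .
\]
Since $s_0>\frac d2+1$, Young's convolution inequality gives
\[
\|[W,w\cdot\nabla]\tilde z\|_0+\|W(\tilde z\cdot\nabla\tilde y)\|_0\lesssim\|w\|_{s_0}\big(1+\|W\tilde z\|_0\big).
\]
The operator $W$ has order $N$, so $W\tilde z\in C_tH^1\cap C_t^1L^2$, and the $L^2$ energy identity yields
\[
\Big|\frac d{dt}\log\big(1+\|W\tilde z\|_0^2\big)\Big|\lesssim\|w\|_{s_0}
\]
uniformly in $R$. The right hand side is integrable in time. Along a sequence of times $\|w\|_{s_0}\to0$, and then by interpolation $\|W\tilde z\|_0\leq R^2\|\tilde z\|_N\to0$. Integrating backward from these times shows that $\|W\tilde z(0)\|_0$ is bounded independently of $R$. Letting $R\to\infty$ gives $\tilde z(0)\in H^{N+2}$, and therefore $u_0\in H^{N+2}$. \qed

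\begin{thebibliography}{99}

\bibitem{A} A. Agrachev, \emph{Some open problems}, in Geometric Control Theory and Sub-Riemannian Geometry, Springer INdAM Ser. 5, Springer, 2014, 1--13.

\bibitem{AS} A. Agrachev and A. Sarychev, \emph{Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing}, Comm. Math. Phys. 265 (2006), 673--697.

\bibitem{ABC} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.

\bibitem{BM} P. Baldi and R. Montalto, \emph{Quasi-periodic incompressible Euler flows in 3D}, Adv. Math. 384 (2021), 107730.

\bibitem{BRS} V. Barbu, S. S. Rodrigues and A. Shirikyan, \emph{Internal exponential stabilization to a nonstationary solution for 3D Navier--Stokes equations}, SIAM J. Control Optim. 49 (2011), 1454--1478.

\bibitem{BT} V. Barbu and R. Triggiani, \emph{Internal stabilization of Navier--Stokes equations with finite-dimensional controllers}, Indiana Univ. Math. J. 53 (2004), 1443--1494.

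\bibitem{CZZ} W. Chen, Z. Zhang and J. Zhou, \emph{Global well-posedness for the 3-D MHD equations with partial diffusion in the periodic domain}, Sci. China Math. 65 (2022), 309--318.

\bibitem{C96} J.-M. Coron, \emph{On the controllability of 2-D incompressible perfect fluids}, J. Math. Pures Appl. 75 (1996), 155--188.

\bibitem{C99} J.-M. Coron, \emph{On the null asymptotic stabilization of the two-dimensional incompressible Euler equations in a simply connected domain}, SIAM J. Control Optim. 37 (1999), 1874--1896.

\bibitem{CL} J.-M. Coron and Q. L\"u, \emph{Local rapid stabilization for a Korteweg--de Vries equation with a Neumann boundary control on the right}, J. Math. Pures Appl. 102 (2014), 1080--1120.

\bibitem{EHS} T. Elgindi, W. Hu and V. \v{S}ver\'ak, \emph{On 2d incompressible Euler equations with partial damping}, Comm. Math. Phys. 355 (2017), 145--159.

\bibitem{Gi} J. S. Gibson, \emph{A note on stabilization of infinite dimensional linear oscillators by compact linear feedback}, SIAM J. Control Optim. 18 (1980), 311--316.

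\bibitem{G00} O. Glass, \emph{Exact boundary controllability of 3-D Euler equation}, ESAIM Control Optim. Calc. Var. 5 (2000), 1--44.

\bibitem{G05} O. Glass, \emph{Asymptotic stabilizability by stationary feedback of the two-dimensional Euler equation: the multiconnected case}, SIAM J. Control Optim. 44 (2005), 1105--1147.

\bibitem{GT} Y. Guo and I. Tice, \emph{Almost exponential decay of periodic viscous surface waves without surface tension}, Arch. Ration. Mech. Anal. 207 (2013), 459--531.

\bibitem{HITW} J. K. Hunter, M. Ifrim, D. Tataru and T. K. Wong, \emph{Long time solutions for a Burgers--Hilbert equation via a modified energy method}, Proc. Amer. Math. Soc. 143 (2015), 3407--3412.

\bibitem{K} T. Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Lecture Notes in Math. 448, Springer, 1975, 25--70.

\bibitem{NR} V. Nersesyan and M. Rissel, \emph{Localized and degenerate controls for the incompressible Navier--Stokes system}, arXiv:2212.01221.

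\bibitem{N10} H. Nersisyan, \emph{Controllability of 3D incompressible Euler equations by a finite-dimensional external force}, ESAIM Control Optim. Calc. Var. 16 (2010), 677--694.

\bibitem{N13} H. Nersisyan, \emph{Stabilization of the 2D incompressible Euler system in an infinite strip}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013), 737--762.

\bibitem{PZZ} R. Pan, Y. Zhou and Y. Zhu, \emph{Global classical solutions of three dimensional viscous MHD system without magnetic diffusion on periodic boxes}, Arch. Ration. Mech. Anal. 227 (2018), 637--662.

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985), 685--696.

\bibitem{S} A. Shirikyan, \emph{Euler equations are not exactly controllable by a finite-dimensional external force}, Phys. D 237 (2008), 1317--1323.

\bibitem{P1} \emph{Optimal numbers of actuators and outputs for semiglobal stabilization of the three-dimensional Navier--Stokes equations}, preprint, arXiv:2612.44243.

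\bibitem{P2} \emph{Global approximate controllability for the Navier--Stokes equations with finite-dimensional localized forces}, preprint, arXiv:2612.24546.

\bibitem{P3} \emph{Global controllability of the Navier--Stokes equations with a scalar control}, preprint, arXiv:2612.48905.

\end{thebibliography}

\end{document}
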